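\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bD}{\mathbb D}
\newcommand{\sX}{\mathscr X}
\newcommand{\tX}{\widetilde{\mathscr X}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
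\newcommand{\cR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The linear Shafarevich conjecture in families]{The Linear Shafarevich Conjecture\\ in Smooth Families and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It follows from the simultaneous uniformization theorem of Bers that a family of compact Riemann surfaces over a disk has a holomorphically convex universal cover. We prove this for every smooth projective family whose fibers have linear fundamental group, in any dimension and over any base with Stein universal cover. Over a point, this is the theorem of Eyssidieux, Katzarkov, Pantev and Ramachandran.

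We deduce the Shafarevich conjecture for projective manifolds that fiber smoothly over a curve with such fibers, and for a class of iterated fibrations. The fundamental group of the total space is not assumed to be linear.

The main new tool is a plurisubharmonic function on the universal cover of the family. It measures the degree of trace functions on the character variety of the fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex space is \emph{holomorphically convex} if it admits a proper holomorphic map to a Stein space. Shafarevich \cite{Sha13} asked whether the universal cover of a smooth projective variety always has this property. Call a group \emph{linear} if it has a finite-dimensional complex representation with finite kernel. After work of Katzarkov and Ramachandran on surfaces \cite{KR98} and of Eyssidieux on reductive representations \cite{Eys04}, a positive answer for all linear fundamental groups was obtained in \cite{EKPR12}. There are now versions for compact K\"ahler manifolds \cite{CCE15} and for quasi-projective varieties \cite{DYK23,BBT24}. Counterexamples without the linearity hypothesis were announced in \cite{OAI26a,OAI26b}.

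In these positive results the representation lives on a compact or algebraic variety. Here we treat families, and we only ask for a representation on one fiber.

\subsection{Simultaneous uniformization in higher dimension}
The relative form of Shafarevich's question is the following.

\begin{question}\label{q}
Let $f:\sX\to S$ be a smooth projective family. Suppose that the universal cover of $S$ is Stein and that those of the fibers are holomorphically convex. Is the universal cover of $\sX$ holomorphically convex?
\end{question}

For families of abelian varieties the answer is elementary, and for families of curves it comes from the theorem of Bers \cite{Ber60}. Ohsawa \cite{Ohs96} considered arbitrary coverings of a family of curves over the disk, and Col\c{t}oiu and Diederich \cite{CD00} proved a local result for singular one-dimensional fibers. For $n$-dimensional fibers, Miyazawa \cite{Miy02} studied $n$-completeness of coverings. To our knowledge, Question \ref{q} was open for fibers of dimension at least two with linear fundamental group, even over a small disk. We settle this case.

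\begin{thmx}[=Theorem \ref{thm:linear}]\label{A}
Let $f:\sX\to S$ be a smooth projective family over a complex manifold whose universal cover is Stein. If the fundamental group of a fiber is linear, then the universal cover of $\sX$ is holomorphically convex.
\end{thmx}

\begin{rem}
Smoothness of $f$ cannot be dropped. If an elliptic fibration over a disk has a cycle of rational curves as its only singular fiber, then its universal cover contains an infinite connected chain of compact curves. Nor is the passage from small open sets of $S$ to all of $S$ formal, since there are non-Stein $\C^2$-bundles over the disk \cite{Dem78}. We do not treat non-projective K\"ahler families, or general bases with holomorphically convex universal cover.
\end{rem}

\subsection{Reductive coverings in families}
Recall the theorem of Eyssidieux.

\begin{thm}[\cite{Eys04}]\label{Eys}
Let $X$ be a smooth projective variety and let $\Gamma_0$ be the intersection of the kernels of all semisimple representations $\pi_1(X)\to\GL_N(\C)$. Then $\widetilde X/\Gamma_0$ is holomorphically convex.
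\end{thm}

Most of the paper is devoted to its relative version, which makes no assumption on the fundamental group of the fibers.

\begin{thmx}[=Theorem \ref{thm:red}]\label{B}
Let $f:\sX\to S$ be a smooth projective family over a simply connected Stein manifold. Let $\Gamma_0$ be the intersection of the kernels of all semisimple representations $\pi_1(\sX)\to\GL_N(\C)$. Then $\tX/\Gamma_0$ is holomorphically convex.
\end{thmx}

The known proofs of Theorem \ref{Eys} use plurisubharmonic functions of quadratic growth that come from harmonic maps to buildings. In a family, such functions have unbounded negative Levi form in the directions of the base. We replace them as follows. For $\gamma\in\pi_1(\sX)$, let $\ell(\gamma)$ be the degree of the polynomial map $\varrho\mapsto\varrho(\gamma)$. We show that $\log(1+\ell)$ is at bounded distance from a plurisubharmonic function on the total space (Theorem \ref{thm:degree}). Where $\ell$ is bounded, Lipschitz functions on the fibers suffice, and these can be moved to nearby fibers and glued. For this we must know that complex local systems alone detect the Shafarevich morphism infinitesimally (Proposition \ref{prop:null}).

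Several techniques are borrowed. The regularity of harmonic metrics and twisted harmonic forms in families is due to Deng, Mese and Wang \cite{DMW24}; real analyticity of the metrics is proved in \cite{HSYZ26}. We complexify the parameter, as El Emam and Sagman \cite{ES25} do on Riemann surfaces, and then apply the loop group factorization of \cite{DPW98} (see also \cite{Dan15}). Lemma \ref{WKB} is a soft form of the WKB estimate of \cite{KNPS15}. Lemma \ref{integral} adapts the counting argument of \cite{EG18,dJE24}. The gluing in \S\ref{sec:red} is modeled on \cite{Ric68}, and the passage from the reductive to the linear case follows the plan of \cite{EKPR12}.

\subsection{Applications to fibered projective manifolds}
A local system on a fiber need not extend to any finite cover of the total space. Thus the following cases of the Shafarevich conjecture are not covered by \cite{EKPR12}. A fundamental group is called \emph{large} if the universal cover has no compact analytic subset of positive dimension.

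\begin{corx}\label{C}
Let $X$ be a projective manifold. Its universal cover is holomorphically convex in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $X$ is a smooth family over a curve, and the fibers have linear fundamental group.
\item There is a tower $X=X^{(m)}\to X^{(m-1)}\to\dots\to X^{(0)}=\{\mathrm{pt}\}$ of smooth projective families whose fibers have linear fundamental groups, and these groups are large except possibly for $X^{(m)}\to X^{(m-1)}$.
\end{enumerate}
If all the groups in {\rm(b)} are large, the universal cover is Stein.
\end{corx}

\subsection{Notation and conventions}\label{notation}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item A \emph{smooth projective family} is a proper holomorphic submersion $f:\sX\to S$ of connected complex manifolds, with connected fibers $X_t$, such that some line bundle on $\sX$ is ample on every fiber. For a space $M$ over $S$ we write $M_t$ and $M|_U$ for its fibers and restrictions, and $f$ for its projection.
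\item Except in Lemma \ref{pi1} and \S\ref{end}, $S$ is Stein and simply connected, and $q$ is a smooth strictly plurisubharmonic (psh) exhaustion of $S$. We put $\Gamma=\pi_1(\sX)=\pi_1(X_t)$ (Lemma \ref{pi1}) and fix $N$. Let $\Irr$ be the set of irreducible representations $\Gamma\to\GL_n(\C)$ with $n\le N$, and set
\[
\Gamma_0=\bigcap_{\varrho\in\Irr}\ker\varrho,\qquad \Lambda=\Gamma/\Gamma_0,\qquad W=\tX/\Gamma_0 .
\]
By Theorem \ref{Eys}, each $W_t$ is partitioned by its maximal compact connected analytic subsets. We call them \emph{blocks}.
\item Let $L:\Lambda\to\R$ be such that $\gamma\mapsto L(\gamma\gamma')-L(\gamma)$ is bounded for each $\gamma'$. Over a compact subset of $S$, the space $W$ is covered by the translates of a compact set $F_0$. We regard $L$ as a function there by setting $L(x)=L(\gamma)$ for some $\gamma$ with $x\in\gamma F_0$. This is well defined up to a bounded error.
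\item A flat frame $G$ with monodromy $\varrho$ satisfies $G(\gamma x)=G(x)\varrho(\gamma^{-1})$. We write $\|\cdot\|$ for operator norms and $\Lev$ for the Levi form.
\end{enumerate}

We use four standard facts about reduced complex spaces.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item\label{S1} Plurisubharmonicity can be tested on holomorphic disks \cite[Theorem 5.3.1]{FN80}. Hence psh functions descend to psh functions along proper surjections with connected fibers.
\item\label{S2} A space with a real-valued strictly psh exhaustion, not necessarily continuous, is Stein \cite[Theorem 6.1]{FN80}.
\item\label{S3} If $u$ is continuous and psh, and each $\{u<c\}$ is holomorphically convex, then so is the whole space. Indeed, the Remmert reductions form an increasing family of Runge pairs \cite{Nar62}, whose union is Stein \cite{Ste56}.
\item\label{S4} A continuous psh function $u$ on a closed analytic subset $A$ of a Stein space is a uniform limit, on compact sets, of restrictions of continuous psh functions. This is Bremermann's argument. For $K\subset A$ compact and holomorphically convex, the set $\{(a,w):a\in K,\ |w|\le e^{-u(a)}\}$ is holomorphically convex in $A\times\C$ \cite{Nar62}. Expanding separating functions in powers of $w$, one approximates $u$ by functions $\max_j k_j^{-1}\log|g_j|$, and the holomorphic functions $g_j$ extend.
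\end{enumerate}

\section{Harmonic bundles in families}
This section produces holomorphic objects on the total space out of harmonic bundles on the fibers. We first justify our convention on $\Gamma$.

\begin{lem}\label{pi1}
For a smooth projective family over a simply connected base, $\pi_1(X_t)\to\pi_1(\sX)$ is an isomorphism.
\end{lem}
\begin{proof}
We need $\pi_2(S)\to\pi_1(X_t)$ to be trivial. The relatively ample bundle has a metric whose curvature is a closed $2$-form, nondegenerate on the fibers. So the pullback of $f$ by a smooth map $S^2\to S$ is a Hamiltonian fibration. It has a section, because the orbits of a loop of Hamiltonian diffeomorphisms of a closed symplectic manifold are contractible \cite[\S9.1]{MS12}.
\end{proof}

\subsection{Preliminaries on harmonic bundles}
Let $(V,D)$ be a semisimple flat bundle on a projective manifold. A harmonic metric gives a decomposition $D=\partial+\db+\theta+\theta^*$, where $\partial+\db$ is unitary and $(V,\db,\theta)$ is a Higgs bundle. Put $D'=\partial+\theta^*$ and $D''=\db+\theta$. We recall from \cite{Cor88,Sim92,Sim94,Sim97}:
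\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H1} Harmonic metrics are compatible with pullbacks, duals, conjugates and tensor products, and $\theta=0$ if the monodromy is trivial. Irreducible flat bundles correspond to stable Higgs bundles with vanishing rational Chern classes, and the semistable ones are extensions of these. The Betti and Dolbeault moduli spaces are homeomorphic, the locus of nilpotent Higgs fields is compact, and the fixed points of the $\C^*$-action are the complex variations of Hodge structure.
\item\label{H2} For $\lambda\in\C^*$ the connection $\nabla_\lambda=D+(\lambda^{-1}-1)\theta+(\lambda-1)\theta^*$ is flat. It is irreducible if $D$ is.
\item\label{H3} A $V$-valued form is harmonic if and only if it is killed by $D'$ and $D''$. The Hodge decomposition and the $D'D''$-lemma hold. If a harmonic $1$-form $\alpha$ has components $\alpha',\alpha''$ of types $(1,0),(0,1)$, then $\nabla_\lambda(\lambda^{-1}\alpha'+\alpha'')=0$.
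\end{enumerate}
The joint eigenvalues $\eta_1,\dots,\eta_n$ of $\theta$ are its \emph{eigenforms}. They become holomorphic $1$-forms on a smooth projective generically finite cover, so they are closed. We write $\theta_\varrho$ for the Higgs field of $\varrho$, and $|\theta|^2$ for the Hermitian form $\xi\mapsto|\theta(\xi)|^2$.

\subsection{Complexification of the parameter}
Let $U$ be a small coordinate polydisk centered at a point $0\in S$, and put $X=X_0$. Choose a smooth trivialization $\sX|_U\simeq X\times U$ whose slices $\{x\}\times U$ are holomorphic \cite[Proposition 9.5]{Voi02}. Then $T^{0,1}X_t\subset TX\otimes\C$ depends holomorphically on $t$. A $C^1$ function is holomorphic if it is so on the fibers and on the slices. Forms on $X$ are taken of class $C^m$, for a fixed large $m$.

\begin{prop}\label{complexify}
Let $(V,D)$ be an irreducible flat bundle on $X$. After shrinking $U$, there are $\End V$-valued $1$-forms $\theta(t,s)$ and $\theta^\dagger(t,s)$ on $X$, holomorphic in $(t,s)\in U\times U$, such that:
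\begin{enumerate}[label=(\roman*)]
\item for $s=\bar t$ they are the forms $\theta,\theta^*$ of the harmonic bundle on $X_t$;
\item $\theta(t,s)$ has type $(1,0)$ on $X_t$;
\item $\nabla_\lambda(t,s)=D+(\lambda^{-1}-1)\theta(t,s)+(\lambda-1)\theta^\dagger(t,s)$ is flat for all $\lambda\in\C^*$, and irreducible for $|\lambda|=1$.
\end{enumerate}
Give a tensor product of two such bundles the product connections, and let $\alpha$ be a harmonic $1$-form on $X_0$ with values in it. Then $\alpha',\alpha''$ extend to holomorphic families such that $\alpha'(t,s)$ has type $(1,0)$ on $X_t$ and $\lambda^{-1}\alpha'(t,s)+\alpha''(t,s)$ is $\nabla_\lambda(t,s)$-closed.
\end{prop}
\begin{proof}
A projective embedding over $U$ gives K\"ahler metrics on $X_t$ that are real analytic in $t$. Write a metric on $V$ as $h_0e^a$, with $h_0$ harmonic on $X_0$. The harmonic metric equation is real analytic in $(t,a)$ on H\"older spaces. Its trace is a linear Poisson equation. The linearization of its trace-free part at $(0,0)$ is elliptic and self-adjoint. Its kernel consists of flat trace-free endomorphisms, so it is invertible. By the implicit function theorem and the uniqueness of harmonic metrics, $\theta$ and $\theta^*$ are real analytic in $t$. The harmonic representative of $[\alpha]$ on $X_t$ is $\alpha+Db_t$, where $b_t$ solves a linear elliptic equation, uniquely modulo flat sections. It is therefore real analytic too.

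Expand these forms in powers of $t,\bar t$ and replace $\bar t$ by $s$. The required identities are holomorphic in $(t,s)$. They hold for $s=\bar t$ by \ref{H2} and \ref{H3}, hence everywhere. Irreducibility is an open condition.
\end{proof}

\begin{lem}\label{potential}
Let $\varrho\in\Irr$ and let $Z\subset W_0$ be a block. There is a holomorphic matrix-valued function $P_\varrho(x,s)$ near $Z\times\{0\}$ in $W\times U$, vanishing on $Z\times\{0\}$, such that along the fibers $W_t$
\begin{equation}\label{dP}
dP_\varrho=-g^{-1}\theta(t,s)\,g
\end{equation}
for a continuous invertible matrix $g$.
\end{lem}
\begin{proof}
Trivialize $V$ on $W$ by a $D$-flat frame, and write $\nabla_\lambda(t,s)=d+A_\lambda$. Let $G$ solve $dG=-A_\lambda G$ along the fibers, with $G=1$ on a slice through a point of $Z$. For $|\lambda|=1$ it is single-valued on $W|_U$, by (iii). It is holomorphic in $s$ and along the slices. By \ref{H1}, $\theta$ and $\theta^*$ vanish on a desingularization of $Z$. Hence $G=1$ on $Z\times\{0\}$.

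Near $Z\times\{0\}$ the loop $\lambda\mapsto G$ is thus close to $1$ in the algebra of absolutely convergent Fourier series. By the inverse function theorem it factors as
\[
G=G_+G_-,\qquad G_-=1+P_\varrho\lambda^{-1}+O(\lambda^{-2}),
\]
where $G_+^{\pm1}$ have no negative Fourier modes, and both factors depend holomorphically on $G$. Along the fibers,
\[
dG_-\,G_-^{-1}=-G_+^{-1}A_\lambda G_+-G_+^{-1}dG_+ .
\]
The left side has only negative modes. The negative part of the right side is $-\lambda^{-1}g^{-1}\theta(t,s)g$, where $g=G_+|_{\lambda=0}$. This has type $(1,0)$. So $G_-$ is holomorphic, and \eqref{dP} follows.
\end{proof}

The same construction works at $(t,\bar t)$ in place of $(0,0)$, for a block of $W_t$. It also works for tensor products.

\subsection{The relative Hodge moduli space}
Fix a holomorphic section of $f$ over $U$. Let $\cR\to U\times\C$ be the space whose fiber over $(t,\lambda)$ parametrizes semistable bundles with integrable $\lambda$-connection on $X_t$, of rank at most $N$, with vanishing rational Chern classes and a frame at the section. The family $\sX|_U$ is pulled back from a Hilbert scheme, so the following results of Simpson apply.
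\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M1} $\cR$ is a fine moduli space for holomorphic families \cite{Sim94}, \cite[\S4]{Sim97}. A point $z$ with $\lambda\neq0$ has a monodromy $\varrho_z$, that of $\lambda^{-1}\nabla$, which depends holomorphically on $z$.
\item\label{M2} For every compact $K\subset U$ there is a compact set $\cK\subset\cR$, containing no nilpotent Higgs bundle, with the following property. For all $t\in K$ and $\varrho\in\Irr$, some $z\in\cK$ over $t$ has $\lambda\ne0$ and $\varrho_z\simeq\varrho$.
\item\label{M3} Let $\varrho$ be semisimple of rank $n$, and let $z$ be the point $(V,\db+\lambda\theta^*,\lambda\partial+\theta)$ given by its harmonic bundle on $X_t$. The completion at $z$ of the fiber $\cR_{(t,\lambda)}$ is isomorphic to that of $\Hom(\Gamma,\GL_n)$ at $\varrho$. This is the isosingularity principle \cite[II, \S10]{Sim94}, \cite[\S9]{Sim97}.
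\end{enumerate}
To obtain \ref{M2}, take the good quotient of $\cR$ by changes of frame, remove the nilpotent cone, and divide by $\C^*$. The result is proper over the base \cite[\S11]{Sim97}. Compact sets lift to compact sets through both quotients; for the good quotient see \cite{Nee85}.

\begin{lem}\label{cover}
Let $z\in\cR$ lie over $(0,0)$, and let $B$ be an irreducible component of the germ $(\cR,z)$. Then $B$ has arbitrarily small representatives that are finite branched coverings of a polydisk $U'\times\bD_\ep\times\bD^k$, compatibly with the projection to $U\times\C$.
\end{lem}
\begin{proof}
We first show that $\cR\to U\times\C$ is flat at $z$. The flat locus is open and invariant under changes of frame, so we may assume that $z$ is polystable. Apply Proposition \ref{complexify} to its stable summands. By (ii), the $(0,1)$-part of $\nabla_\lambda(t,s)$ on $X_t$, and $\lambda$ times its $(1,0)$-part, are regular at $\lambda=0$. They define a holomorphic germ $\sigma:(U\times U\times\C,0)\to(\cR,z)$.

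For $z'\in\cR$, let $d_j(z')$ be the length of $\cO/\mathfrak m^j$, where $(\cO,\mathfrak m)$ is the local ring of the fiber at $z'$. The set $\{d_j\ge d_j(z)\}$ is analytic. By \ref{M3} it contains $\sigma(t,\bar t,\lambda)$, hence also $\sigma(t,0,\lambda)$. Let $I$ be the ideal of the section $\sigma(t,0,\lambda)$. The coherent $\cO_{U\times\C}$-module $\cO_\cR/I^j$ then has constant fiber dimension near the origin, so it is free. As this holds for all $j$, the ring $\cO_{\cR,z}$ is flat over the base \cite[Theorem 22.1]{Mat86}.

Thus $(t,\lambda)$ is a regular sequence. The depth of a local ring is at most the dimension of each of its components. Applying this at the generic points of the central fiber of $B$, we see that this fiber has dimension $k=\dim B-\dim U-1$. Choose $k$ functions having $z$ as an isolated common zero on it. Together with $(t,\lambda)$ they give the covering.
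\end{proof}

\section{Plurisubharmonicity of the degree}
Our goal here is Theorem \ref{thm:degree}. It is the step that controls the directions of the base globally.

\subsection{A WKB lemma}
\begin{lem}\label{WKB}
Let $A_j$ be $n\times n$ matrices of holomorphic $1$-forms on a ball, converging locally uniformly to a Higgs field $\theta$. Let $\lambda_j\to0$ with $|\lambda_j|/\lambda_j\to\mu$, and let $G_j$ be invertible solutions of $\lambda_j\,dG_j=-A_jG_j$. The functions $|\lambda_j|\log\|\wedge^kG_j\|$ are psh and locally uniformly Lipschitz. Suppose that, up to additive constants, they converge to functions $\Psi_k$. Then at almost every point the eigenforms of $\theta$ can be numbered so that
\[
d\Psi_k=-\re\mu(\eta_1+\dots+\eta_k),\qquad 1\le k\le n .
\]
\end{lem}
\begin{proof}
The first assertion follows from the equation. Let $x$ be a point where all $\Psi_k$ are differentiable. For positive integers $m_1,\dots,m_n$, put $\Psi=\sum m_k\Psi_k$ and $\tau(g)=\bigotimes_k(\wedge^kg)^{\otimes m_k}$. Choose a $C^1$ function $\chi$ such that $\Psi-\chi$ has a strict local maximum at $x$. Write $d\chi_x=d\Psi_x=\re a$ with $a$ complex linear. There are local maximum points $x_j\to x$ of $|\lambda_j|\log\|\tau(G_j)\|-\chi$, on a fixed neighborhood of $x$.

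Let $e_1,\dots,e_n$ be a subsequential limit of the left singular vectors of $G_j(x_j)$, ordered by decreasing singular values. Put $e=\bigotimes_k(e_1\wedge\dots\wedge e_k)^{\otimes m_k}$. For every vector $v$,
\[
G_j(x_j+|\lambda_j|v)\,G_j(x_j)^{-1}\longrightarrow\exp(-\mu\theta_x(v)).
\]
The maximum property therefore gives $|\tau(\exp(-\mu\theta_x(v)))e|\le e^{\re a(v)}$. By Liouville's theorem, $\tau(\exp(-\mu\theta_x(v)))e=e^{a(v)}e$. So $\theta_x$ preserves the flag defined by $(e_i)$. With the numbering given by this flag, $a=-\mu\sum_km_k(\eta_1+\dots+\eta_k)$.

There are finitely many numberings, so one of them occurs for a set of vectors $(m_k)$ spanning $\R^n$. This numbering has the required property.
\end{proof}

A change of frame or of metric alters the functions in the lemma by $O(|\lambda_j|)$. So we may apply it, in local holomorphic charts and frames, to flat frames along any convergent sequence in $\cR$, and to their pullbacks.

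\subsection{The degree function}
Fix a finite symmetric generating set of $\Gamma$. Let $\|\varrho\|$ be $3$ plus the largest norm of the image of a generator, and put
\[
|\varrho|=\inf_g\log\|g\varrho g^{-1}\|\ge1 .
\]
Let $\overline\Irr$ be the Zariski closure of $\Irr$ in $\coprod_{n\le N}\Hom(\Gamma,\GL_n)$. For a regular function $\phi$ on $\overline\Irr$, let $\deg\phi$ be the least $d\ge0$ such that $\phi=O(\|\varrho\|^d)$. Pass to the normalization of the projective closure of $\overline\Irr$. Then $\deg\phi$ is the maximum of $0$ and the finitely many numbers $-\mathrm{ord}_E(\phi)/m_E$, where $\sum m_EE$ is the divisor at infinity. This gives:
\begin{enumerate}[label=(D\arabic*),leftmargin=*]
\item\label{D1} There is $\delta_0>0$ such that every $\phi$ with $\deg\phi<\delta_0$ is locally constant.
\item\label{D2} On an irreducible component where $\phi_0\not\equiv0$, one has $\deg\phi\le\deg(\phi_0\phi)+C(\phi_0)$.
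\item\label{D3} If $\phi$ is invariant under conjugation and $\deg\phi>0$, there are $\varrho_j\in\Irr$ with $|\varrho_j|\to\infty$ and $\log|\phi(\varrho_j)|\ge(\deg\phi-o(1))|\varrho_j|$.
\end{enumerate}

\begin{dfn}[Degree]
For $\gamma\in\Gamma$, let $\ell(\gamma)$ be the largest degree of an entry of $\varrho\mapsto\varrho(\gamma)$.
\end{dfn}

The function $\ell$ is subadditive and factors through $\Lambda$. Passing to dual representations shows that $\ell(\gamma^{-1})=\ell(\gamma)$.

\begin{lem}\label{trace}
There are a finite set $\Xi\subset\Gamma$ and a constant $C$ such that $\ell(\gamma)\le C+\max_{w\in\Xi}\deg\tr\varrho(\gamma w)$ for all $\gamma$.
\end{lem}
\begin{proof}
On each irreducible component choose $w_1,\dots,w_{n^2}$ whose images generically form a basis of the matrix algebra. Put $\phi_0=\det(\tr\varrho(w_iw_j))$. By Cramer's rule, $\phi_0\varrho(\gamma)$ is a combination of the functions $\tr\varrho(\gamma w_i)$ with regular coefficients independent of $\gamma$. Now use \ref{D2}.
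\end{proof}

\begin{lem}\label{scale}
Let $\cK$ be as in \ref{M2}. There is $c>0$ such that $c\le|\lambda|\,|\varrho_z|\le c^{-1}$ for all $z\in\cK$ with $\lambda\ne0$.
\end{lem}
\begin{proof}
On a compact subset of $\cR$, parallel transport along a fixed path has norm at most $e^{C/|\lambda|}$. This gives the upper bound.

Suppose that $|\lambda_j|\,|\varrho_{z_j}|\to0$. Then $\lambda_j\to0$, and we may assume that $z_j$ converges to a Higgs bundle $z\in\cK$ on some $X_t$. Choose flat frames $G_j$ whose monodromies $\varrho_j$ satisfy $|\lambda_j|\log\|\varrho_j\|\to0$. Subsequential limits $\Psi_k$ as in Lemma \ref{WKB} are then $\Gamma$-invariant psh functions on $\widetilde X_t$, so they are constant. Hence all eigenforms of $z$ vanish. This contradicts the choice of $\cK$.
\end{proof}

\subsection{Construction of the psh function}
\begin{lem}\label{patch}
Let $M\to S$ be holomorphic, let $L:M\to\R$ be a function, and let $S'\Subset S$ be open. Suppose that each point of $\overline{S'}$ has a neighborhood $U$ such that $M|_U$ carries a (strictly) psh function at bounded distance from $L$. Then so does $M|_{S'}$.
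\end{lem}
\begin{proof}
Take finitely many such functions $u_i$ over $U_i\Subset S$, and open sets $U_i'\Subset U_i$ covering $\overline{S'}$. Assume $|u_i-L|\le C$. Let $\chi_i$ be smooth on $S$, equal to $0$ on $U_i'$ and to $-2C-1$ near $\partial U_i$. For large $A$, the function $\max_i(u_i+\chi_i\circ f)+A\,q\circ f$ works.
\end{proof}

\begin{thm}\label{thm:degree}
For every open set $S'\Subset S$ there is a psh function $\psi$ on $W|_{S'}$ such that $\psi-\log(1+\ell)$ is bounded.
\end{thm}
\begin{proof}
By Lemma \ref{patch} it suffices to work near a point $0\in S$. Let $\cK$ be as in \ref{M2}, for a compact neighborhood of $0$. By Lemma \ref{cover} and compactness, there are finitely many irreducible branched coverings $B_i$ with the following property. For $(t,\lambda)$ small, each point of $\cK$ over $(t,\lambda)$ lies in some $B_i'$, the part of $B_i$ over the closed polydisk $\frac12\overline\bD{}^{k_i}$. We take the $B_i$ so small that the universal bundle is trivial over $B_i$ on each chart of a finite atlas near $X_0$.

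Discard those $B_i$ that contain no point with $\lambda\neq0$ and irreducible monodromy. In the others such points are dense, so $\varrho_z\in\overline\Irr$ for all $z\in B_i$ with $\lambda\ne0$. The flat frame $G_z$ that extends the given frame is therefore single-valued on $W_t$. Set
\[
F(x,\lambda)=\max\Big\{\log^+\|G_z(x)\| : z\in\textstyle\bigcup B_i'\text{ over }(f(x),\lambda)\Big\},\qquad
\nu(x)=\limsup_{\lambda\to0}|\lambda|F(x,\lambda),
\]
with $F=0$ if no $B_i$ is left. The function $\nu$ does not depend on the metric used.

\begin{claim}
There are $c,C>0$ such that $c\,\ell-C\le\nu\le C(1+\ell)$.
\end{claim}
\begin{proof}
Let $x\in F_0$. The matrices $G_z(x)^{\pm1}$ and the number $\|\varrho_z\|$ are bounded by $e^{C/|\lambda|}$. Since $G_z(\gamma x)=G_z(x)\varrho_z(\gamma^{-1})$, we get
\begin{equation}\label{upper}
|\lambda|\log\|G_z(\gamma x)^{\pm1}\|\le C(1+\ell(\gamma))+C_\gamma|\lambda| .
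\end{equation}
This proves the upper bound.

For the lower bound we may assume that $\ell(\gamma)$ is large. By Lemma \ref{trace}, some $\phi=\tr\varrho(\gamma^{-1}w)$ with $w\in\Xi$ has $\deg\phi\ge\ell(\gamma)-C>0$. Take $\varrho_j$ as in \ref{D3}, and represent it by $z_j\in\cK$ over $(f(x),\lambda_j)$. By Lemma \ref{scale}, $\lambda_j\to0$ and $|\lambda_j|\,|\varrho_j|\ge c$. In particular $z_j\in\bigcup B_i'$ for large $j$. As $|\phi(\varrho_j)|\le e^{C/|\lambda_j|}\|G_{z_j}(\gamma x)\|$, we obtain $\nu(\gamma x)\ge c\deg\phi-C$.
\end{proof}

On a chart, compute $F$ in holomorphic frames. Then $\log^+\|G_z(x)\|$ is a continuous psh function of $(x,z)$. This property survives taking the maximum over the fibers of a branched covering, and then over $\frac12\overline\bD{}^{k_i}$. So $F$ is psh in $(x,\lambda)$ for $\lambda\neq0$.

We finish with Lelong's argument for the type of an entire function \cite{LG86}. For $w\in\C^*$,
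\[
|w|\,\nu(x)=\limsup_{R\to\infty}\ \frac1R\max_{|w'|=|w|}F\Big(x,\frac1{Rw'}\Big).
\]
The functions on the right are psh in $(x,w)$, and locally uniformly bounded by \eqref{upper}. Hence $|w|\nu^*(x)$ is psh, where $\nu^*$ is the upper semicontinuous regularization. So $|e^h|\nu^*$ is psh for every local holomorphic function $h$, which means that $\log\nu^*$ is psh or identically $-\infty$. Take $\psi=\log(1+\nu^*)$.
\end{proof}

\section{The relative Shafarevich morphism}
We now contract the blocks of $W$. The functions of Lemma \ref{potential} will do this once we know the following statement on a single fiber.

\begin{prop}\label{prop:null}
Let $\iota:\bD\to W_t$ be a holomorphic disk with $\iota^*\theta_\varrho=0$ for all $\varrho\in\Irr$. Then $\iota(\bD)$ lies in a block.
\end{prop}

Let $T$ be a projective desingularization of the Zariski closure of the image of the disk in $X_t$. The disk lifts to $T$ with Zariski dense image. It suffices to show that $\pi_1(T)$ has finite image in $\Lambda$.

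\subsection{The foliation defined by the eigenforms}
\begin{lem}\label{nilpotent}
For every $\varrho\in\Irr$, the pullback of $\theta_\varrho$ to $T$ is nilpotent.
\end{lem}
\begin{proof}
Choose finitely many members of $\Irr$ whose eigenforms span a space of the largest possible dimension $m$ at a general point of $T$. Suppose $m>0$. On a Zariski open set $T^\circ$ these closed forms define a regular foliation $\cG$ of codimension $m$, to which the disk is tangent. By maximality and \ref{H1}, the eigenforms of every Higgs bundle in $\cR_{(t,0)}$ vanish on $\cG$.

Let $\Delta\subset T^\circ$ be a transversal ball of diameter $\ep$. Call a loop \emph{elementary} if it consists of a path in a leaf with endpoints in $\Delta$, joined to the center of $\Delta$ by two paths in $\Delta$ of length at most $\ep$. Let $\Pi\subset\pi_1(T)$ be generated by the elementary loops.

\begin{claim}\label{small}
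For small $\ep$, the character of $\varrho|_\Pi$ is locally constant on $\overline\Irr$.
\end{claim}
\begin{proof}
By \cite{Pro76} it suffices to consider $\phi=\tr\varrho(\gamma)$, where $\gamma$ is a product of at most $2^N$ elementary loops. If $\deg\phi>0$, take $\varrho_j$ as in \ref{D3} and represent it by $z_j\in\cK$ over $(t,\lambda_j)$. We may assume that $z_j$ converges. Any limit $\Psi_1$ in Lemma \ref{WKB} is Lipschitz, and its differential kills $\cG$ almost everywhere. So it is constant on the lifted leaves. Along a subsequence, parallel transport along each leafwise part of $\gamma$ thus has norm $e^{o(1/|\lambda_j|)}$. Along each remaining part it has norm $O(e^{C\ep/|\lambda_j|})$. By Lemma \ref{scale}, $\deg\phi\le C'\ep$, with $C'$ independent of $\gamma$ and $\ep$. We conclude by \ref{D1}.
\end{proof}

Let $\varrho$ be one of the chosen representations, let $\mu\in\{1,\sqrt{-1}\}$, and put $\lambda_j=1/(j\mu)$. By \ref{H2} and Claim \ref{small}, the monodromies of the $\nabla_{\lambda_j}$ all have the same semisimplification on $\Pi$. After conjugation they therefore converge pointwise on the countable group $\Pi$. Apply Lemma \ref{WKB} to the corresponding flat frames on $\widetilde T$. The limits $\Psi_k$ are $\Pi$-invariant and constant on the lifted leaves.

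Restrict all these functions, for all choices of $\varrho$ and $\mu$, to a lift of $\Delta$. We get a Lipschitz map $\Delta\to\R^M$ that takes the same value at any two points of the same leaf. By Lemma \ref{WKB}, its differential is injective almost everywhere. So it is injective on a Borel set $A\subset\Delta$ of positive measure \cite[3.2.2]{Fed69}. Each leaf meets $A$ at most once.

Let $\beta=\sum\sqrt{-1}\,\eta\wedge\bar\eta$, summed over the chosen eigenforms. This form is bounded on $T^\circ$, and $\beta^m$ is an invariant transverse volume form for $\cG$. Let $\omega$ be a K\"ahler form on $T$, and let $L_a$ be the leaf through $a$. Then
\[
\int_A\Big(\int_{L_a}\omega^{\dim T-m}\Big)\beta^m\le\int_{T^\circ}\beta^m\wedge\omega^{\dim T-m}<\infty .
\]
So $L_a$ has finite volume for almost all $a\in A$. Such a leaf meets each small flow box in finitely many plaques. It is thus closed in $T^\circ$, and its closure in $T$ is algebraic by Bishop's theorem \cite{Bis64}. These leaves fill a set of positive measure, and the Chow variety has countably many components. Hence the general leaf is algebraic, and $\cG$ has a nonconstant rational first integral. This function is constant on our Zariski dense disk, a contradiction.
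\end{proof}

\subsection{Integrality}
Let $\Sigma$ be the set of isomorphism classes of the pullbacks to $\pi_1(T)$ of the members of $\Irr$. It is a constructible subset of the affine character variety of $T$. It is bounded, by Lemma \ref{nilpotent} and \ref{H1}. Hence $\Sigma$ is finite. It is stable under $\mathrm{Aut}(\C)$.

\begin{lem}\label{integral}
The characters of the members of $\Sigma$ take values in the algebraic integers.
\end{lem}
\begin{proof}
The pullback is locally constant on $\Irr$. We may therefore twist by characters in the identity component of $\Hom(\Gamma,\C^*)$. So each $\sigma\in\Sigma$ is the pullback of every point of some irreducible component $M_\sigma$ of a moduli space of irreducible representations of $\Gamma$ with fixed rank and fixed determinant of finite order.

Fix a prime $p$, and spread out $T\to X_t$ over a finitely generated ring. We use the construction of de Jong and Esnault \cite[\S2.2]{dJE24}, which lifts any point of the smooth locus of the reduced moduli space, in large residue characteristic $p'$, to an arithmetic local system. Applied to the finitely many $M_\sigma$, it gives the following. There are a prime $p'$ and a good reduction $T_k\to X_k$, over a finite field $k$ of characteristic different from $p$ and $p'$, such that each $M_\sigma$ contains the monodromy of a geometrically irreducible lisse $\overline\Q_{p'}$-sheaf $E_\sigma$ on $X_k$ with finite determinant. Here we use specialization of fundamental groups and an isomorphism $\overline\Q_{p'}\simeq\C$.

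By \cite{Laf02,Dri12}, $E_\sigma$ is pure of weight $0$. For any isomorphism $\overline\Q_p\simeq\C$ it has a companion $E_\sigma'$, that is, a lisse $\overline\Q_p$-sheaf with the same local $L$-factors. Let $E_1,E_2$ be pure of weight $0$ on a smooth projective variety of dimension $d$ over $k$. By \cite{Del80} they are geometrically semisimple, and the dimension of the space of geometric homomorphisms between them is the number of poles of $L(E_1^\vee\otimes E_2,u)$ on the circle $|u|=|k|^{-d}$. This number is the same for companions.

It follows that each $E_\sigma'$ defines a member of $\Irr$, and that the pullbacks of the $E_\sigma'$ to $T$ are pairwise non-isomorphic. So they exhaust $\Sigma$. Their traces lie in $\overline{\mathbb Z}_p$. Since $p$ and the isomorphism were arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Let $\tau=\bigoplus_{\sigma\in\Sigma}\sigma$. It is semisimple with traces in $\mathbb Z$. The trace form is nondegenerate on the algebra spanned by its image, so this image is discrete. The finite set $\Sigma$ is stable under the $\C^*$-action, hence pointwise fixed. So $\tau$ underlies a variation of Hodge structure. Its period map is holomorphic and proper on $\widetilde T/\ker\tau$. The differential is the Higgs field, so the map is constant on a lift of the disk. The corresponding fiber is compact, and its image in $T$ is an algebraic set containing the disk, hence all of $T$. Thus $\widetilde T/\ker\tau$ is compact. Since $\ker\tau$ is the kernel of $\pi_1(T)\to\Lambda$, we are done.
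\end{proof}

\subsection{Contraction of the blocks}
\begin{thm}\label{thm:contract}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There is a proper holomorphic map $r:W\to Y$ onto a normal complex space over $S$, with $r_*\cO_W=\cO_Y$, whose fibers are the blocks. The group $\Lambda$ acts properly on $Y$.
\item For every compact $K\subset S$ there is a finite set $\cF\subset\Irr$ with the following property. For $t\in K$, any disk in $W_t$ on which the $\theta_\varrho$, $\varrho\in\cF$, vanish lies in a block.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Z\subset W_0$ be a block and $x\in Z$. By Noetherianity, the functions $P_\varrho(\cdot,0)$, $\varrho\in\Irr$, define an analytic germ in $(W_0,x)$, and finitely many of them suffice. By \eqref{dP} and Proposition \ref{prop:null}, every disk through $x$ in this germ lies in $Z$. So the germ is $(Z,x)$. By compactness, there is a finite collection $P=(P_\varrho)$ and a relatively compact neighborhood $\Omega_0$ of $Z$ in $W$ such that $Z$ is the zero set of $H=(f,P(\cdot,0))$ in $\overline{\Omega_0}$. For small $\delta$, the map $H$ is proper from $\Omega=\Omega_0\cap\{|H|<\delta\}$ to a ball. These sets $\Omega$ form a basis of neighborhoods of $Z$.

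Let $Z'\subset W_t$ be a block meeting $\Omega$. Apply Lemma \ref{potential} to $Z'$ at the point $(t,\bar t)$. Holomorphic functions are constant on $Z'$, so $\theta(t,s)$ vanishes along $Z'$ for $s$ near $\bar t$. By analytic continuation it vanishes along $Z'$ for all $s$, in particular for $s=0$. By \eqref{dP}, $H$ is locally constant on $Z'$, and hence $Z'\subset\Omega$. The connected components of the fibers of $H|_\Omega$ are therefore exactly the blocks meeting $\Omega$. The Stein factorizations of these maps glue. The quotient is Hausdorff because each block has a basis of saturated neighborhoods. This proves (i).

For small $t$, the map $P(\cdot,\bar t)$ is close to $P(\cdot,0)$ on $\overline{\Omega_0}$. So its fibers in $W_t\cap\Omega_0$ through points near $Z$ are compact. By \eqref{dP}, the finite collection satisfies (ii) for disks through such points. Finitely many of these neighborhoods cover $W|_K$ modulo $\Lambda$, which proves (ii).
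\end{proof}

\section{Holomorphic convexity in families: reductive case}\label{sec:red}
In this section we combine Theorems \ref{thm:degree} and \ref{thm:contract} to prove Theorem \ref{B}.

\subsection{Functions on a single fiber}
\begin{lem}\label{levi}
Let $G$ be a flat frame of the harmonic bundle of $\varrho\in\Irr$ on $W_t$. Put $\varphi_\varrho=\sum_k\log|\wedge^kG|^2$, using Hilbert--Schmidt norms. Then $\varphi_\varrho$ is Lipschitz and psh, and
\[
\Lev\varphi_\varrho+\sum_i|\eta_i|^2\ge c_N|\theta_\varrho|^2
\]
for a constant $c_N>0$.
\end{lem}
\begin{proof}
Let $v$ be a flat section of a harmonic bundle, so that $\partial v=-\theta v$ and $\db v=-\theta^*v$. Put $M=\theta(\xi)$. Then $\partial|v|^2(\xi)=-2\langle Mv,v\rangle$ and $\Lev|v|^2(\xi)=2|Mv|^2+2|M^*v|^2$. Hence $\log|v|^2$ is Lipschitz, and
\[
\Lev\log|v|^2(\xi)=2\,\frac{|(Mv)^\perp|^2+|(M^*v)^\perp|^2}{|v|^2},
\]
where $\perp$ is the projection orthogonal to $v$.

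Apply this to $v=\wedge^kG$, and write $\theta_\varrho(\xi)=(M_{ij})$ in the basis $(e_i)$ of left singular vectors of $G$. The largest singular value of $v$ belongs to $e_1\wedge\dots\wedge e_k$, and its square is at least $2^{-N}|v|^2$. Keeping only this column, we see that the Levi form is at least $2^{-N}\sum_{i\le k<j}(|M_{ij}|^2+|M_{ji}|^2)$. So $\Lev\varphi_\varrho$ controls all off-diagonal entries. A diagonal matrix with zero eigenvalues is zero, and the inequality follows by homogeneity and compactness.
\end{proof}

Fix $S'=\{q<c_0\}$. Take $\cF$ as in Theorem \ref{thm:contract}(ii) for $\overline{S'}$, and enlarge it to be stable under duality. Then
\[
L(\gamma):=\sum_{\varrho\in\cF}\sum_k\log\|\wedge^k\varrho(\gamma^{-1})\|^2\ge0 .
\]

\begin{lem}\label{fiber}
For each $t\in\overline{S'}$ there is a continuous psh function $\Phi$ on $W_t$ with the following property. On every open set where $\ell$ is bounded, $d\Phi$ and $\Phi-L$ are bounded, and $\Lev\Phi\ge c\sum_{\varrho\in\cF}|\theta_\varrho|^2$ for some $c>0$.
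\end{lem}
\begin{proof}
For $\varrho\in\cF$, let $G_j$ be the flat frame of $\nabla_{1/j}$ with a fixed value at a base point. Let $\Psi_{\varrho,k}$ be subsequential limits of $j^{-1}\log\|\wedge^kG_j\|$. They are Lipschitz psh functions on $W_t$, and $|\Psi_{\varrho,k}|\le C(1+\ell)$ as in \eqref{upper}. For a Lipschitz psh function, $\Lev e^\Psi\ge e^\Psi|\partial\Psi|^2$ in the sense of currents. By Lemma \ref{WKB}, $\sum_k|\partial\Psi_{\varrho,k}|^2$ dominates a fixed multiple of $\sum_i|\eta_i|^2$. In view of Lemma \ref{levi}, we can take
\[
\Phi=\sum_{\varrho\in\cF}\Big(\varphi_\varrho+\sum_ke^{\Psi_{\varrho,k}}\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{B}}
\begin{thm}[=Theorem \ref{B}]\label{thm:red}
The space $Y$ is Stein. In particular, $W$ is holomorphically convex.
\end{thm}
\begin{proof}
By \ref{S3} it suffices to show that $Y|_{S'}$ is Stein. Let $|\gamma|$ be a word length on $\Lambda$, and put $L_1(\gamma)=L(\gamma)+|\gamma|^{1/2}$. Let $\psi$ be given by Theorem \ref{thm:degree} over a neighborhood of $\overline{S'}$. By \ref{S1} it descends to $Y$. Its local oscillation is uniformly bounded, since that of $\ell$ is. After rescaling and adding a constant, we may assume that $\psi\ge1$ and that every point has a neighborhood on which $\psi$ varies by less than $1/2$. Put $M_d=\{\psi<d\}$. This is an open subset of $Y$ on which $\ell$ is bounded.

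\begin{claim}\label{extend}
For each $d$, every point of $\overline{S'}$ has a neighborhood $U$ such that $M_d|_U$ carries a strictly psh function at bounded distance from $L_1$.
\end{claim}
\begin{proof}
Call the point $0$, and let $\Phi$ be the function of Lemma \ref{fiber}, viewed on $Y_0$. For $y\in Y_0$, Lemma \ref{potential} gives a holomorphic map $P=(P_\varrho(\cdot,0))_{\varrho\in\cF}$ near $y$ in $Y$. By Theorem \ref{thm:contract}(ii), $y$ is an isolated zero of $P$ in $Y_0$. So on a small neighborhood $O$ of $y$, a function $b=\mathrm{const}-|P|^2$ is positive at $y$ and negative on $\partial O\cap Y_0$.

The map $Y/\Lambda\to S$ is proper. We thus find finitely many such pairs $(O_i,b_i)$, a number $\delta>0$ and a neighborhood $U$ of $0$ such that
\begin{itemize}
\item the translates of the sets $O_i\cap\{b_i>\delta\}$ cover $Y|_U$;
\item $b_i<-\delta$ on $\partial O_i\cap Y_0$.
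\end{itemize}
We may assume that $O_i\Subset O_i^+$, where $O_i^+$ is Stein and relatively compact in the domain of $b_i$.

Let $E$ be the set of pairs $(i,\gamma)$ such that $\gamma\overline{O_i}$ meets $M_d$. Then $\ell(\gamma)$ is bounded on $E$. By \eqref{dP} and Lemma \ref{fiber}, there is $\kappa>0$ such that all the functions
\[
\Phi\circ\gamma-L(\gamma)+\kappa b_i,\qquad(i,\gamma)\in E,
\]
are psh on $O_i^+\cap Y_0$. Their pullbacks to $W_0$ are uniformly bounded and uniformly Lipschitz. So they form a precompact family on $\overline{O_i}\cap Y_0$. By \ref{S4}, each is within $\kappa\delta/4$, on this set, of a continuous strictly psh function $v_{i,\gamma}$ on $O_i^+$. By precompactness we can take the $v_{i,\gamma}$ from a \emph{finite} list. On $\gamma\overline{O_i}$ define
\[
u_{i,\gamma}=v_{i,\gamma}\circ\gamma^{-1}+L(\gamma)+(A+|\gamma|)^{1/2}.
\]
Choose $A$ so large that the last terms differ by less than $\kappa\delta/4$ whenever two of these compact sets meet.

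For two pairs in $E$, consider the compact set
\[
Q=\gamma(\partial O_i)\cap\gamma'\big(\overline{O_{i'}}\cap\{b_{i'}\ge\delta\}\big).
\]
On $Q\cap Y_0$ the terms $\Phi$ cancel, and $u_{i',\gamma'}-u_{i,\gamma}\ge2\kappa\delta-\frac34\kappa\delta>\kappa\delta$. After translation by $\gamma^{-1}$, only finitely many sets $Q$ occur, and only finitely many differences up to additive constants. So after shrinking $U$ once, we have $u_{i',\gamma'}>u_{i,\gamma}$ on $Q|_U$ in all cases.

Thus, in $M_d|_U$, each $u_{i,\gamma}$ is dominated near the boundary of its domain by another of these functions. The function $y\mapsto\max\{u_{i,\gamma}(y):y\in\gamma O_i\}$ is therefore strictly psh. It is at bounded distance from $L_1$.
\end{proof}

By Claim \ref{extend} and Lemma \ref{patch}, for each integer $j\ge0$ there is a strictly psh function $u_j$ on $M_{j+2}|_{S'}$ with $|u_j-L_1|\le C_j$. Choose numbers $A_j\ge C_j+j$ with $A_{j+1}>2(C_j+C_{j+1}+2A_j)$, and set
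\[
u=\max\{u_j+A_j(\psi-j):\ j\ge0,\ \psi<j+2\}.
\]
Near a boundary point of $M_{j+2}$ we have $j+\frac32<\psi<j+\frac52$. There the term of index $j+1$ is defined and exceeds the term of index $j$. The term with $j+1\le\psi<j+2$ is at least $L_1$, and the terms with $j\ge\psi+1$ are at most $L_1-j$. Hence $u$ is locally a finite maximum of strictly psh functions, and $u\ge L_1$. So $u+(c_0-q\circ f)^{-1}$ is a strictly psh exhaustion of $Y|_{S'}$. By \ref{S2}, this space is Stein.
\end{proof}

\section{Holomorphic convexity in families: linear case}
It remains to treat the unipotent part of a representation. We do this through one abelian covering of $W$.

\subsection{An abelian covering}
Consider the cocycles $\Gamma\to V_1\otimes V_2$ with $V_1,V_2\in\Irr$. They restrict to homomorphisms on $\Gamma_0$. Let $\Gamma_1\subset\Gamma_0$ be the common kernel of these homomorphisms, and put $W^1=\tX/\Gamma_1$. The group $\Gamma_0/\Gamma_1$ is abelian and torsion free.

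\begin{lem}\label{periods}
Let $Z\subset W_0$ be a block, and let $\alpha$ be a harmonic $1$-form on $X_0$ with values in $V_1\otimes V_2$, written in a flat frame on $W$. There is a holomorphic vector-valued function $u$, on the preimage in $W^1$ of a neighborhood of $Z$, with the following property. For $\gamma\in\Gamma_0$, the function $u\circ\gamma-u$ descends to $W$. If $\gamma$ is a loop in $Z$, its value on $Z$ is $\int_\gamma\alpha'$.
\end{lem}
\begin{proof}
Set $s=0$, and take $G=G_+G_-$ as in the proof of Lemma \ref{potential}, for $V_1\otimes V_2$. By Proposition \ref{complexify}, the form $G^{-1}(\lambda^{-1}\alpha'+\alpha'')$ is closed on the fibers. Let $w$ be its fiberwise primitive on $\tX|_U$ that vanishes on the base slice. For $\gamma\in\Gamma_0$ we have $w\circ\gamma-w=c_\gamma(t,\lambda)$, where $c$ is a cocycle for the monodromy of $\nabla_\lambda(t,0)$. For $|\lambda|=1$ this monodromy is a tensor product of two members of $\Irr$. So $w$ descends to $W^1$.

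Let $u$ be the coefficient of $\lambda^{-1}$ in $G_-w$. It is holomorphic along the slices. Along the fibers, $\db(G_-w)=G_+^{-1}(\alpha'')^{0,1}$ has no negative modes. Hence $u$ is holomorphic. The function $u\circ\gamma-u$ is the coefficient of $\lambda^{-1}$ in $G_-c_\gamma$, so it descends to $W$. On $Z$ we have $G=G_-=1$, which gives the last assertion.
\end{proof}

\begin{prop}\label{abelian}
The manifold $W^1$ is holomorphically convex.
\end{prop}
\begin{proof}
By Theorem \ref{thm:red} and \ref{S3}, it suffices to treat the preimage of a relatively compact Stein open set $Y'\subset Y$. Choose a connected Stein open set $Y''$ with $Y'\Subset Y''\Subset Y$, and put $W''=r^{-1}(Y'')$. The image $A$ of $\pi_1(W'')$ in $\Gamma_0/\Gamma_1$ is free abelian of finite rank. The preimage of $W''$ in $W^1$ is a disjoint union of copies of a connected $A$-covering $\widehat W\to W''$.

Let $\cE$ be the sheaf on $W''$ of holomorphic functions $u$ on $\widehat W$ such that $u\circ a-u$ is $A$-invariant for every $a\in A$. It is locally free of finite rank, so $r_*\cE$ is coherent. A germ $u$ of $r_*\cE$ at $y$ defines a homomorphism
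\[
c_u(y):A\to\C,\qquad a\mapsto(u\circ a-u)|_{r^{-1}(y)} .
\]

We claim that no nonzero $a\in A\otimes\R$ is killed by all the $c_u(y)$. Suppose that $a$ is killed by all of them. Put $Z=r^{-1}(y)$, and let $A_Z\subset A$ be the image of $\pi_1(Z)$. A neighborhood of $Z$ deformation retracts onto $Z$. So locally constant functions $u$ realize all homomorphisms that vanish on $A_Z$, and hence $a\in A_Z\otimes\R$. Lemma \ref{periods}, applied to $\alpha$ and to $\bar\alpha$, gives $\int_a\alpha'=\int_a\alpha''=0$. Thus $a$ is killed by all the cocycles defining $\Gamma_1$. Their common kernel in $A\otimes\C$ is stable under $\mathrm{Aut}(\C)$, hence defined over $\Q$. It meets $A$ trivially, so $a=0$.

By Cartan's Theorem A and compactness, there are global sections $u=(u_1,\dots,u_k)$ of $r_*\cE$ and $c>0$ such that $|c_u(y)(a)|\ge c|a|$ for all $y\in\overline{Y'}$ and $a\in A$. So $|u(ax)|\ge c|a|-|u(x)|$ over $Y'$. The map $(r,u)$ from the preimage of $Y'$ in $\widehat W$ to the Stein space $Y'\times\C^k$ is therefore proper.
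\end{proof}

The next lemma is a variant of the strictness argument in \cite[\S3]{EKPR12}.

\begin{lem}\label{strict}
Let $\varrho:\Gamma\to\GL_N(\C)$ be any representation, and let $Z\subset W^1$ be a compact connected analytic subset. Then $\varrho$ is trivial on the image of $\pi_1(Z)$.
\end{lem}
\begin{proof}
Since $S$ is Stein, $Z$ lies over a fiber $X_t$. On $X_t$, write the flat bundle of $\varrho$ as $(V,D+a)$. Here $(V,D)$ is a direct sum of members of $\Irr$, and $a=\sum_{k\ge1}a_k$, with $a_k$ on the $k$-th block superdiagonal.

We can arrange that $D'a=0$. Indeed, suppose that $D'a_i=0$ for $i<k$. Flatness gives $Da_k=-\sum_{i+j=k}a_i\wedge a_j$, so $D''D'a_k=0$. By the $D'D''$-lemma, $D'a_k=D'Db$ for a section $b$ of the $k$-th superdiagonal. The gauge transformation $1-b$ replaces $a_k$ by $a_k-Db$ and does not change the earlier terms.

By the Hodge decomposition, $a=\alpha+D'b$ for a harmonic form $\alpha$ and a section $b$ of $\End V$. Pull back to a desingularization $Z'$ of a component of $Z$. There $(V,D)$ is trivial, $D'=\partial$ and $D''=\db$. The form $\alpha$ is harmonic on $Z'$, and its periods vanish by the definition of $\Gamma_1$. So $\alpha=0$ and $a=\partial b$ on $Z'$. The $(1,1)$-part of the flatness equation reads $\db\partial b=0$. Hence $b$ is constant, and $a=0$ on $Z'$.

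Every loop in $Z$ is homotopic to a concatenation of paths that lift to such desingularizations. Its holonomy for $D+a$ thus equals its holonomy for $D$, which is trivial.
\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{C}}\label{end}
\begin{thm}[=Theorem \ref{A}]\label{thm:linear}
Let $f:\sX\to S$ be a smooth projective family such that $\widetilde S$ is Stein and $\pi_1(X_t)$ is linear. Then $\tX$ is holomorphically convex.
\end{thm}
\begin{proof}
Pulling back the family, we may assume that $S$ is Stein and simply connected. By Lemma \ref{pi1} there is a representation $\varrho:\Gamma\to\GL_N(\C)$ with finite kernel. Let $W^1\to Y^1$ be the Remmert reduction, which exists by Proposition \ref{abelian}. By Lemma \ref{strict}, the covering
\[
W^2:=\tX/(\Gamma_1\cap\ker\varrho)\longrightarrow W^1
\]
is trivial over a neighborhood of each fiber of $W^1\to Y^1$. So it is the pullback of a covering of $Y^1$. Coverings of Stein spaces are Stein \cite{Ste56}, and hence $W^2$ is holomorphically convex. So is its finite covering $\tX$.
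\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In case (a), apply Theorem \ref{A} if the base has positive genus. If the base is $\mathbb P^1$, then $\pi_1(X)$ is linear by Lemma \ref{pi1}, and we apply the theorem over a point.

In case (b), suppose that the universal cover of $X^{(j-1)}$ is Stein. By Theorem \ref{A}, that of $X^{(j)}$ is holomorphically convex. By Lemma \ref{pi1}, the fibers of the map between these covers are the universal covers of the fibers of $X^{(j)}\to X^{(j-1)}$. If the latter have large fundamental groups, the universal cover of $X^{(j)}$ has no compact analytic subset of positive dimension, so it is Stein. The result follows by induction on $j$.
\end{proof}

\end{document}
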